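# Effective uniform Artin–Rees and Briançon–Skoda theorems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give explicit values for the constants in Huneke's uniform Artin–Rees and Briançon–Skoda theorems. Over an $n$-dimensional regular local ring containing a field, the uniform Artin–Rees number of every finitely generated module is bounded linearly by its homological degree. For a Cohen–Macaulay module of multiplicity $e$ the bound is $e+n-1$, which is optimal to within $1$. We deduce an explicit Briançon–Skoda exponent for every reduced equidimensional complex singularity. On a Cohen–Macaulay variety of dimension $d$ and degree $D$ it is at most $D^2+2d-3$, and quadratic growth is necessary. Without the Cohen–Macaulay hypothesis, the worst-case growth is doubly exponential in the number of variables.

## 1. Introduction

### The problem

Lärkäng and Wulcan [LW] compute the Andersson–Wulcan residue current [AW1] of an Artinian monomial ideal by comparing its resolution with a Koszul complex, and they relate the current to the multiplicity of the ideal. Among the applications of these currents that they list are three division theorems:

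- the uniform Artin–Rees lemma [Sz1];
- the Briançon–Skoda theorem on a singular variety [ASS];
- degree bounds for polynomial ideal membership on a singular variety [AW2].

Each contains a constant that comes from the singularities of a residue current and is left undetermined.

The first two theorems are due to Huneke [Hu]. They were recently extended to quasi-excellent rings by Ma, McDonald, R.G. and Schwede [MMRS], again without values for the constants. The problem of estimating the Briançon–Skoda constant by invariants of the ring is raised in [Hu, Remark 4.14], [HV, p. 657] and [ASS, §1]. The corresponding Artin–Rees question is raised in [ELSV]. We bound all three constants in terms of multiplicities.

### Previous explicit bounds

For a principal ideal $(f)$ on a smooth complex $n$-fold, Ein, Lazarsfeld, Smith and Varolin [ELSV] proved that $n\ell$ is a uniform Artin–Rees number, where $\ell$ is the jumping length of $f$. They extended this to multiplier ideals, and obtained $\tau(f)+n$ when $f$ has an isolated singularity with Tjurina number $\tau(f)$. Luo and Polstra [LP, §5] treat principal ideals in terms of $F$-pure thresholds.

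The Briançon–Skoda number $b$, defined below, is at most $d-1$ for a $d$-dimensional pseudo-rational singularity [LT]. It is at most $d$ for Du Bois and $F$-pure singularities [MMRS]. It is known for irreducible plane curves [Sz2], and there are results for certain isolated singularities [HV].

I know of no earlier bound in terms of multiplicities for arbitrary modules, and of no bound in terms of the degree for arbitrary singular varieties, even hypersurfaces.

### Results

Throughout, $(S,\mathfrak m)$ is a regular local ring of dimension $n\ge1$ containing a field of any characteristic. A bar denotes integral closure. For a finitely generated module $M\neq0$, let $e(M)$ be its Hilbert–Samuel multiplicity and $p=n-\dim M$ its codimension. Put $\alpha(0)=0$ and define, by induction on dimension,
$$\alpha(M)=e(M)+n-1+\sum_{l>p}\alpha\big(\operatorname{Ext}^l_S(M,S)\big).$$
Thus $\alpha(M)=e(M)+n-1$ when $M$ is Cohen–Macaulay.

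With $d=\dim M$, Vasconcelos's homological degree [Va] is
$$\operatorname{hdeg}M=e(M)+\sum_{i=0}^{d-1}\tbinom{d-1}{i}\operatorname{hdeg}\operatorname{Ext}_S^{n-i}(M,S).$$
Since $\dim\operatorname{Ext}_S^{n-i}(M,S)\le i$, induction gives
$$\alpha(M)\le\min\{\,n\operatorname{hdeg}M,\ \operatorname{hdeg}M+2^{d}(n-1)\,\}.$$

**Theorem A.** *Let $M\ne0$ be a finitely generated $S$-module and let $k=\alpha(M)$. For every ideal $I\subset S$ and all $m,i\ge1$, the map*
$$\operatorname{Tor}^S_i\big(M,S/\overline{I^{m+k}}\big)\longrightarrow\operatorname{Tor}^S_i(M,S/I^m)$$
*is zero. Consequently, if $F'\subset F$ are $S$-modules with $F/F'\cong M$, then*
$$\overline{I^{m+k}}\,F\cap F'\subset I^mF'.$$

The theorem applies to modules over any quotient of $S$. It therefore covers all analytic local rings and all complete local rings containing a field.

Next let $(X,0)\subset(\mathbb C^n,0)$ be a reduced analytic germ of pure dimension $d\geq1$. Put $R=\mathcal O_{X,0}$ and $S=\mathcal O_{\mathbb C^n,0}$. The *Briançon–Skoda number* $b(X)$ is the least $b\ge0$ such that $\overline{I^{m+b}}\subset I^m$ for all ideals $I\subset R$ and all $m\ge1$. Equivalently [LJT], the estimate $|\phi|\le C|I|^{m+b}$ on $X$ implies $\phi\in I^m$.

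Given a finite map $x:(X,0)\to(\mathbb C^d,0)$ and $y\in R$, let $\chi$ be the characteristic polynomial of $y$ over $\mathbb C\{x\}$. Let $\Delta(X)$ be the least order of vanishing at $0$ of the discriminant of such a $\chi$. Put
$$\epsilon(X)=\sum_{l>n-d}\alpha\big(\operatorname{Ext}^l_S(R,S)\big)\le n\,\big(\operatorname{hdeg}R-e(R)\big).$$
This number vanishes exactly when $X$ is Cohen–Macaulay.

**Theorem B.** $\quad b(X)\le\Delta(X)+n+d-2+2\epsilon(X)$.

**Theorem C.** *Let $V\subset\mathbb C^n$ be a reduced algebraic variety of pure dimension $d\ge1$ and degree $D$, and let $v\in V$.*

1. *If $V$ is Cohen–Macaulay at $v$, then $b(V,v)\le D^2+2d-3$.*
2. *In all cases, $b(V,v)\le(2D)^{2^{O(n)}}$, with an absolute implied constant.*

The next statement is a version of [AW2, Theorem A] in which the undetermined constant is replaced by these bounds.

**Corollary D.** *Let $V$ be as in Theorem C. Let $\widehat V$ be the affine cone over its projective closure, and let $\mu>b(\widehat V,0)$ be an integer. Suppose that $F_1,\dots,F_r$ are polynomials of degree at most $\delta$, where $\delta\geq1$, and that $\Phi$ is a polynomial with $|\Phi|\le C|F|^\mu$ locally on $V$. Then*
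$$\Phi=\sum F_jQ_j\ \text{ on }V,\qquad \deg F_jQ_j\le\deg\Phi+\mu\,\delta^dD.$$
*If $\widehat V$ is Cohen–Macaulay, one may take $\mu=D^2+2d$.*

Section 6 shows that $e+n-1$ cannot be lowered below $e+n-2$, that $D^2$ cannot be lowered below $D^2/4$, and that doubly exponential growth occurs.

### Method

As in [LW], we compare a module with Koszul complexes, but Čech cochains take the place of currents. After an alteration, the top-dimensional part of $M$ is filtered by $e(M)$ sheets, each resolved by a Koszul complex. We divide on formal balls of radius $|I|$ and allow Čech $q$-cochains to lose $q$ powers of $I$. With this bookkeeping each sheet costs one power of $I$, whatever its codimension. Returning to $S$ costs $n-1$ powers.

The return step is a filtered form of the argument in [MMRS, §2]. The passage from Artin–Rees to Briançon–Skoda through a Jacobian element is Huneke's idea [Hu].

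Besides standard commutative algebra, Theorem A uses the following result.

**Splitting theorem** (Bhatt [Bh]). *If $S$ is a regular Noetherian ring and $Y\to\operatorname{Spec}S$ is proper and surjective, then $S\to R\Gamma(Y,\mathcal O_Y)$ has a left inverse in $D(S)$.*

## 2. Reduction of Theorem A to one estimate

In this section modules are finitely generated, and complexes are bounded with finitely generated homology. We write $H_i=H^{-i}$ and $C^*=R\operatorname{Hom}_S(C,S)$. Recall that $\overline{I^{m+n-1}}\subset I^m$ in $S$ [LS].

Let $\theta:C\to C'$ be a morphism in $D(S)$. Its *loss* $\kappa(\theta)$ is the least $k\ge n-1$ such that
$$H_i\big(C\otimes^L_SS/\overline{I^{m+k}}\big)\longrightarrow H_i\big(C'\otimes^L_SS/I^m\big)$$
is zero for all ideals $I$ and all $m,i\ge1$. It is $\infty$ if there is no such $k$. If $C$ or $C'$ is zero, we set $\kappa(\theta)=0$ instead. Write $\kappa(C)=\kappa(\mathrm{id}_C)$. Directly from the definition,
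$$\kappa(\theta)\le\min\{\kappa(C),\kappa(C')\},\qquad\kappa(C[-1])\le\kappa(C),\qquad\kappa(C^{\oplus r})\le\kappa(C).$$

**Lemma 2.1.** *For an exact triangle $C'\xrightarrow{f}C\xrightarrow{g}C''$ we have $\kappa(C)\le\kappa(f)+\kappa(g)$.*

*Proof.* This is clear if one of the three terms is zero. Otherwise let $a=\kappa(f)$ and $b=\kappa(g)$, and take a class in $H_i(C\otimes^LS/\overline{I^{m+a+b}})$. Its image in $H_i(C\otimes^LS/\overline{I^{m+a}})$ is killed by $g$, so it comes from $H_i(C'\otimes^LS/\overline{I^{m+a}})$. It therefore vanishes in $H_i(C\otimes^LS/I^m)$. ∎

The main estimate is the following. It is proved in Section 3.

**Proposition 2.2.** *Let $M\neq0$ be a module of codimension $p$, and let $N$ be a module of codimension at least $p$. Every morphism $\theta:M\to N^*[p]$ in $D(S)$ satisfies $\kappa(\theta)\le e(M)+n-1$.*

**Proposition 2.3.** *Let $M\ne0$ have codimension $p$. Then $\kappa(M)\le\alpha(M)$, and $\kappa(M^*[j])\le\alpha(M)$ for all $j\le p$.*

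*Proof.* We use induction on $\dim M$. The module $E_l=\operatorname{Ext}^l_S(M,S)$ vanishes for $l<p$ and has codimension at least $l$. At each prime of height $p$, the modules $K=E_p$ and $M$ have the same length. Hence $K$ has codimension $p$ and $e(K)=e(M)$.

Truncation gives a triangle, and dualizing gives a second one:
$$K\to M^*[p]\to Z,\qquad\qquad Z^*[p]\to M\to K^*[p].\tag{1}$$
Here $Z$ is an iterated extension of the complexes $E_l[p-l]$ with $l>p$. Likewise $Z^*[p]$ is an iterated extension of the complexes $E_l^*[l]$ with $l>p$. By induction and Lemma 2.1, both have loss at most $\sum_{l>p}\alpha(E_l)$.

By Proposition 2.2, the maps $K\to M^*[p]$ and $M\to K^*[p]$ have loss at most $e(M)+n-1$. Apply Lemma 2.1 to both triangles. The case $j<p$ follows by shifting. ∎

*Proof of Theorem A.* The first assertion says that $\kappa(M)\le\alpha(M)$. For any ideal $\mathfrak b$, the connecting map $\operatorname{Tor}_1(M,S/\mathfrak b)\to F'/\mathfrak bF'$ has image $(\mathfrak bF\cap F')/\mathfrak bF'$. Naturality for the inclusion $\overline{I^{m+k}}\subset I^m$ gives the second assertion. ∎

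## 3. Proof of Proposition 2.2

Put $C=N^*[p]$, $d=n-p$ and $e=e(M)$. Fix an ideal $I$ and integers $m,i\ge1$. The case $I=0$ is trivial, so assume $I\ne0$.

### 3.1. Coordinates

Completing $S$ and enlarging its coefficient field is faithfully flat and preserves multiplicities. It also sends $\overline{I^t}$ into the integral closure of the extended ideal. So we may assume that
$$S=\Bbbk[[x_1,\dots,x_d,w_1,\dots,w_p]]$$
with $\Bbbk$ infinite.

Choose the coordinates generally, so that $(x)$ is a reduction of $\mathfrak m$ modulo $\operatorname{ann}(M\oplus N)$. Then $M$ and $N$ are finite over $A=\Bbbk[[x]]$, and $\operatorname{rank}_AM=e$.

Duality for the finite map $A\to S/\operatorname{ann}N$ gives $C\cong R\operatorname{Hom}_A(N,A)$ in $D(A)$. Hence:

$$\text{over }A,\ C\text{ is a bounded complex of finite free modules in cohomological degrees}\ge0.\tag{2}$$

Let $T=A[W_1,\dots,W_p]$, mapped to $S$ by $W\mapsto w$. The ring $S$ is the $(W)$-adic completion of $T$, and $M$ is finite over $T$ and complete. Therefore
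$$M\otimes^L_TS\cong M.\tag{3}$$

### 3.2. An alteration

**Lemma 3.1.** *There is a normal integral scheme $Y$, projective, surjective and generically finite over $S$, with the following properties. Write $\mathcal T=\mathcal O_Y[W]$.*

1. *The ideal $\mathcal L=I\mathcal O_Y$ is invertible.*
2. *The $\mathcal T$-module $\mathcal M=(M\otimes_A\mathcal O_Y)/(\mathcal O_Y\text{-torsion})$ has a filtration with $e$ quotients $\mathcal N_1,\dots,\mathcal N_e$. Each $\mathcal N_j$ is a line bundle on $Y$ on which $W$ acts by a tuple $\lambda_j\in\Gamma(Y,\mathcal O_Y)^p$.*
3. *Each ideal $\mathcal L+(w-\lambda_j)\subset\mathcal O_Y$ is invertible.*
4. *$Y$ is covered by $n$ affine open sets.*

*Proof.* Over a finite extension $\mathbb K$ of $\operatorname{Frac}S$, the commuting operators $W_1,\dots,W_p$ on $M\otimes_A\mathbb K$ are simultaneously triangular. So there are surjections of $\mathbb K[W]$-modules
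$$M\otimes_A\mathbb K=V_e\to V_{e-1}\to\dots\to V_0=0,\qquad\dim_{\mathbb K} V_j=j.$$
Each $V_j$ defines a $\mathbb K$-point of the Grassmannian of rank $j$ quotients of $M\otimes_AS$, which is projective over $S$. Take the closure of the resulting point in the product of these Grassmannians, and let $Y$ be its normalization in $\mathbb K$. Normalizations here are finite because $S$ is excellent.

The image $\mathcal V_j$ of $M\otimes_A\mathcal O_Y$ in the constant sheaf $V_j$ is the pullback of the universal quotient, so it is locally free. It is stable under $W$. We have $\mathcal V_e=\mathcal M$, and the kernel $\mathcal N_j$ of the surjection $\mathcal V_j\to\mathcal V_{j-1}$ is a line bundle. This gives (2).

Now blow up the nonzero ideals in (1) and (3), and normalize. The description of the $\mathcal V_j$ is unchanged, so (1)–(3) hold.

The closed fibre of $Y$ has dimension at most $n-1$. In a projective embedding, choose $n$ linear forms without common zeros on that fibre. By properness they have no common zeros on $Y$. This gives (4). ∎

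Fix such a cover. Let $\check C^q(\mathcal F)$ denote the Čech cochains on increasing tuples of indices, with differential $\check d$. Let $\mathscr C^q(\mathcal F)$ be the corresponding sheaf. Both vanish for $q\ge n$.

We write $\rho$ for a local generator of $\mathcal L$ and put $\mathcal O_\infty=\bigcup_t\mathcal L^{-t}$. Since $Y$ is normal, $\overline{I^s}\subset\Gamma(Y,\mathcal L^s)$. For $s\ge1$, define complexes of $S$-modules by
$$\mathsf G_s^q=\check C^q(\mathcal L^{s-q}),\qquad\mathsf Q_s^q=\check C^q(\mathcal O_\infty/\mathcal L^{s-q}).$$
Their differentials are induced by $\check d$, using $\mathcal L^{s-q}\subset\mathcal L^{s-q-1}$. There is a morphism of short exact sequences of complexes
$$\begin{array}{ccccccccc}0&\to&\overline{I^s}&\to&S&\to&S/\overline{I^s}&\to&0\\&&\downarrow&&\downarrow&&\downarrow\\0&\to&\mathsf G_s&\to&\check C(\mathcal O_\infty)&\to&\mathsf Q_s&\to&0.\end{array}\tag{4}$$

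### 3.3. Balls of radius $|I|$

Take variables $\tau=(\tau_1,\dots,\tau_p)$ and set
$$\mathcal B=\bigoplus_{\beta\in\mathbb N^p}\mathcal L^{-|\beta|}\tau^\beta\ \subset\ \mathcal B_\infty=\mathcal O_\infty[\tau].$$
Locally, $\mathcal B$ is the polynomial ring $\mathcal O_Y[a]$ in the variables $a=\tau/\rho$. Make $\mathcal B$ a $\mathcal T$-algebra by $W\mapsto w+\tau$. Define complexes
$$\mathcal P_s^q=\mathscr C^q(\mathcal B_\infty/\mathcal L^{s-q}\mathcal B),\qquad\mathsf P_s=\Gamma(Y,\mathcal P_s).$$
The terms of $\mathcal P_s$ are direct images of quasi-coherent sheaves on affine open sets, so they have no higher cohomology. There are natural maps $\mathcal P_{s+1}\to\mathcal P_s$.

**Lemma 3.2.** *The map $S/\overline{I^s}\to\mathsf Q_s$ factors $T$-linearly through $\mathsf P_s$, compatibly as $s$ varies.*

*Proof.* For $g\in S$, write $g(x,w+\tau)=\sum g_\beta\tau^\beta$ with $g_\beta\in S$. Since $\tau^\beta\in\mathcal L^s\mathcal B$ for $|\beta|\ge s$, this expansion defines a $T$-algebra map $S\to\Gamma(Y,\mathcal B/\mathcal L^s\mathcal B)$.

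We check that this map kills $\overline{I^s}$. Let $v$ be the valuation of a prime divisor on $Y$, and set
$$\tilde v(g)=\min_\beta\big(v(g_\beta)+|\beta|\,v(\rho)\big).$$
This is the Gauss valuation of the power series $g(x,w+\rho a)$ in $a$. It is therefore a valuation, nonnegative on $S$. It is at least $v(\rho)$ on $I$, hence at least $s\,v(\rho)$ on $\overline{I^s}$. By normality of $Y$, every $g\in\overline{I^s}$ satisfies $g_\beta\in\mathcal L^{s-|\beta|}$, as required.

We obtain a chain map $S/\overline{I^s}\to\mathsf P_s$. Setting $\tau=0$ gives a $T$-linear chain map $\mathsf P_s\to\mathsf Q_s$, and the composite is the map in (4). ∎

### 3.4. Each sheet costs one power of $I$

For a bounded complex $\mathcal F$ of quasi-coherent $\mathcal T$-modules, put
$$h_s(\mathcal F)=\mathbb H^{-i}\big(Y,\mathcal F\otimes^L_{\mathcal T}\mathcal P_s\big).$$
Recall that $i\ge1$.

**Lemma 3.3.** *The map $h_{s+1}(\mathcal N_j)\to h_s(\mathcal N_j)$ is zero.*

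*Proof.* Write $\mathcal N=\mathcal N_j$ and $\lambda=\lambda_j$. Resolve $\mathcal N$ over $\mathcal T$ by the Koszul complex of $W-\lambda$, twisted by the line bundle $\mathcal N$. After tensoring with $\mathcal B_\infty$ this becomes the twisted Koszul complex of $w+\tau-\lambda$. Call its differential $\partial$. Congruence modulo $\rho^t$ will mean congruence modulo chains with coefficients in $\mathcal L^t\mathcal B$.

*Claim.* Let $t\in\mathbb Z$, and let $\xi$ be a Koszul chain of positive degree on an affine open set, with coefficients in $\mathcal B_\infty$. If $\partial\xi\equiv0\pmod{\rho^{t+1}}$, then $\xi\equiv\partial\eta\pmod{\rho^t}$ for some chain $\eta$ with coefficients in $\mathcal B_\infty$.

The claim says that a map of quasi-coherent homology sheaves is zero. We may therefore check it over a local ring $\mathcal O$ of $Y$. Let $\gamma$ generate the ideal $(\rho,w-\lambda)$. Then
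$$w+\tau-\lambda=\gamma y,\qquad y=\rho'a+c,\qquad\rho'=\rho/\gamma,\qquad c=(w-\lambda)/\gamma,$$
and $(\rho',c_1,\dots,c_p)=\mathcal O$.

For every $\mathcal O$-module $G$, the Koszul complex of $y$ on $G[a]$ is exact in positive degrees. Indeed, $(\rho',y)$ is the unit ideal, so $\rho'$ acts invertibly on the Koszul homology. We may thus invert $\rho'$, after which $y_1,\dots,y_p$ are polynomial coordinates.

We have $\partial=\gamma\partial_y$, and $\gamma$ divides $\rho$. The hypothesis therefore gives $\partial_y\xi\equiv0\pmod{\rho^t}$. Taking $G=\mathcal O[1/\rho]/\rho^t\mathcal O$, we find $\eta'$ with
$$\xi\equiv\partial_y\eta'=\partial(\eta'/\gamma)\pmod{\rho^t}.$$
Since $\gamma$ is invertible in $\mathcal O[1/\rho]$, the claim follows.

Let $\nabla=\partial\pm\check d$ be the total Koszul–Čech differential. A class in $h_{s+1}(\mathcal N)$ is represented by $\xi=(\xi_q)$. Here $\xi_q$ is a Čech $q$-cochain of Koszul degree $i+q$ with coefficients in $\mathcal B_\infty$, and
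$$\partial\xi_q\pm\check d\xi_{q-1}\equiv0\pmod{\rho^{s+1-q}}.\tag{5}$$
Subtracting a term $\nabla\eta$ preserves (5) and the class.

We arrange, by induction on $q$, that $\xi_q\equiv0\pmod{\rho^{s-q}}$. Suppose this holds in all degrees below $q$. Then $\check d\xi_{q-1}\equiv0\pmod{\rho^{s+1-q}}$, where $\xi_{-1}=0$. By (5), $\partial\xi_q\equiv0\pmod{\rho^{s+1-q}}$. The claim gives a $q$-cochain $\eta_q$ with $\xi_q\equiv\partial\eta_q\pmod{\rho^{s-q}}$. Replace $\xi$ by $\xi-\nabla\eta_q$; this changes only $\xi_q$ and $\xi_{q+1}$.

After $n$ steps, $\xi$ represents zero in $h_s(\mathcal N)$. ∎

Applying Lemma 3.3 to the long exact sequences of the filtration of $\mathcal M$, as in Lemma 2.1, we conclude that
$$h_{s+e}(\mathcal M)\to h_s(\mathcal M)\quad\text{is zero.}\tag{6}$$

**Lemma 3.4.** *The map $H_i(M\otimes^L_SS/\overline{I^{s+e}})\to H_i(C\otimes^L_S\mathsf Q_s)$ induced by $\theta$ is zero.*

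*Proof.* Put $M_Y=M\otimes^L_T\mathcal T$ and $C_Y=C\otimes^L_T\mathcal T$. Their underlying complexes of $\mathcal O_Y$-modules are $M\otimes^L_A\mathcal O_Y$ and $C\otimes^L_A\mathcal O_Y$.

The complex $M_Y$ has cohomology in degrees $\le0$. By (2), $C_Y$ has cohomology in degrees $\ge0$, and $\mathcal H^0(C_Y)$ is a subsheaf of a free $\mathcal O_Y$-module, hence torsion-free. So the base change of $\theta$ factors in $D(\mathcal T)$ as
$$M_Y\to\mathcal H^0(M_Y)\to\mathcal M\to\mathcal H^0(C_Y)\to C_Y.$$
By (6), the map $h_{s+e}(M_Y)\to h_s(C_Y)$ is zero. Resolving $M$ and $C$ by finite projective $T$-modules identifies this map with
$$H_i(M\otimes^L_T\mathsf P_{s+e})\to H_i(C\otimes^L_T\mathsf P_s).$$
Lemma 3.2 now shows that $H_i(M\otimes^L_TS/\overline{I^{s+e}})\to H_i(C\otimes^L_T\mathsf Q_s)$ is zero. By (3), the source equals $H_i(M\otimes^L_SS/\overline{I^{s+e}})$. Compose with the natural map $C\otimes^L_T\mathsf Q_s\to C\otimes^L_S\mathsf Q_s$. ∎

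### 3.5. Returning to $S$

**Lemma 3.5.** *For $s=m+n-1$, the inclusion $\overline{I^s}\to I^m$ factors in $D(S)$ through the map $\overline{I^s}\to\mathsf G_s$.*

*Proof.* Let $f_1,\dots,f_r$ generate $I$. The ideal $(X_1,\dots,X_r)^m\subset\Bbbk[X]$ has a finite linear free resolution, whose $j$-th term is generated in degree $m+j$. Substituting $X=f$ gives a complex $L$ of finite free $S$-modules with an augmentation $\varepsilon:L\to I^m$.

Sheafify the resolution on $\mathbb P^{r-1}$ and pull it back by $f:Y\to\mathbb P^{r-1}$. This gives an exact complex
$$\cdots\to L_1\otimes\mathcal L^{-m-1}\to L_0\otimes\mathcal L^{-m}\xrightarrow{\ \varepsilon\ }\mathcal O_Y\to0.$$
It remains exact on sections over affine open sets. By successive lifting we find a cocycle of total degree zero,
$$u=\sum_ju_j,\qquad u_j\in L_j\otimes\check C^j(\mathcal L^{-m-j}),\qquad\varepsilon u_0=1.$$

For $g\in\mathsf G_s^q$, the cup product $u_j\cup g$ lies in $L_j\otimes\check C^{j+q}(\mathcal L^{n-1-j-q})$. It is zero unless $j+q\le n-1$, so it has no poles. Thus $g\mapsto u\cup g$ is an $S$-linear chain map $\mathsf G_s\to L\otimes\check C(\mathcal O_Y)$.

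The splitting theorem gives a left inverse $\sigma:\check C(\mathcal O_Y)\to S$ in $D(S)$. Consider
$$\overline{I^s}\to\mathsf G_s\xrightarrow{u\cup}L\otimes\check C(\mathcal O_Y)\xrightarrow{1\otimes\sigma}L\xrightarrow{\varepsilon}I^m.$$
This is a morphism between modules, hence an ordinary homomorphism. We have $(\varepsilon\otimes1)(u\cup g)=g$, so its composite with $I^m\subset S$ is $\overline{I^s}\to\check C(\mathcal O_Y)\xrightarrow{\sigma}S$. That composite is the inclusion. ∎

We can now finish the proof of Proposition 2.2. Let $s=m+n-1$. Take a class in $H_i(M\otimes^L_SS/\overline{I^{s+e}})$, and let $\zeta$ be its image in $H_i(C\otimes^L_SS/\overline{I^s})$.

By Lemma 3.4, $\zeta$ vanishes in $H_i(C\otimes^L\mathsf Q_s)$. By (4), its boundary in $H_{i-1}(C\otimes^L\overline{I^s})$ vanishes in $H_{i-1}(C\otimes^L\mathsf G_s)$. By Lemma 3.5, this boundary also vanishes in $H_{i-1}(C\otimes^LI^m)$.

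By (2) we have $H_i(C)=0$, so the boundary map
$$H_i(C\otimes^LS/I^m)\to H_{i-1}(C\otimes^LI^m)$$
is injective. Hence $\zeta$ vanishes in $H_i(C\otimes^LS/I^m)$. Since $s+e=m+(e+n-1)$, this proves Proposition 2.2, and with it Theorem A. ∎

## 4. Proof of Theorem B

Choose $x$, $y$ and $\chi$ as in the definition of $\Delta(X)$, with $\operatorname{disc}\chi\ne0$. Put $A=\mathbb C\{x\}$ and $c=\chi'(y)\in R$. The norm of $c$ is $\pm\operatorname{disc}\chi$, and $R$ is torsion-free over $A$. So $c$ is a nonzerodivisor.

The next lemma is a standard consequence of the ideas of Skoda and Lipman–Sathaye [LS]; compare [La, §9.6]. We include a proof to fix the exponent.

**Lemma 4.1.** *For all ideals $I\subset R$ and all $m\ge1$, we have $c\,\overline{I^{m+d-1}}\subset I^m$.*

*Proof.* We may assume that $I$ is proper. By Krull's intersection theorem it suffices to treat the ideals $I+\mathfrak m^t$. Passing to a reduction, we may then assume that $I$ is $\mathfrak m$-primary with $d$ generators.

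Let $\nu:\widetilde X\to X$ be a projective resolution on which $\mathcal L=I\mathcal O_{\widetilde X}$ is invertible, and let $\omega$ be its canonical bundle. The generators of $I$ give exact Koszul complexes
$$0\to\omega\otimes\mathcal L^{s-d}\to\dots\to(\omega\otimes\mathcal L^{s-1})^{\oplus d}\to\omega\otimes\mathcal L^s\to0.$$
Since $\mathcal L$ is globally generated, Grauert–Riemenschneider vanishing gives $R^q\nu_*(\omega\otimes\mathcal L^t)=0$ for $q>0$ and $t\ge0$. Hence $\nu_*(\omega\otimes\mathcal L^s)=I\,\nu_*(\omega\otimes\mathcal L^{s-1})$ for $s\ge d$. It follows that
$$\nu_*(\omega\otimes\mathcal L^{m+d-1})\subset I^m\,\nu_*\omega.$$

Let $\phi\in\overline{I^{m+d-1}}$ and $dx=dx_1\wedge\dots\wedge dx_d$. Applying the inclusion to $\phi\,dx$ gives $\phi=\sum h_jg_j$, where $h_j\in I^m$ and the $g_j$ are meromorphic with $g_j\,dx\in\nu_*\omega$.

For $r\in R$, the trace $\operatorname{tr}(rg_j)$ is holomorphic off a hypersurface of $\mathbb C^d$ and locally square integrable. It therefore lies in $A$. By Euler's formula, the trace dual of $A[y]$ is $c^{-1}A[y]$. Thus $cg_j\in A[y]\subset R$, and $c\phi\in I^m$. ∎

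Let $k=\kappa(R/cR)$, computed over $S$. If $\phi\in\overline{I^{m+k+d-1}}$, then
$$c\phi\in I^{m+k}\cap cR\subset cI^m.$$
The inclusion follows from the $\operatorname{Tor}_1$ argument in the proof of Theorem A, applied to the preimage of $I$ in $S$. Cancelling $c$ gives
$$b(X)\le d-1+\kappa(R/cR).\tag{7}$$
The same inequality holds if $c$ is replaced by any multiple that is a nonzerodivisor.

If $c$ is a unit, Theorem B follows. Otherwise $R/cR$ has codimension $p+1$ in $S$, where $p=n-d$. For each height one prime $\mathfrak p$ of $A$, the module $R_{\mathfrak p}$ is free over $A_{\mathfrak p}$. The length of $R_{\mathfrak p}/cR_{\mathfrak p}$ is therefore the valuation of the norm of $c$. The associativity formula gives
$$e(R/cR)\le e\big((x);R/cR\big)=\sum_{\mathfrak p}v_{\mathfrak p}(\operatorname{disc}\chi)\,e(A/\mathfrak p)=\operatorname{ord}_0\operatorname{disc}\chi.\tag{8}$$

Now use the notation of (1) with $M=R$. The associated primes of the canonical module $K$ are minimal primes of $R$, so $c$ is regular on $K$. Lift $c$ to $\tilde c\in S$, and tensor the second triangle of (1) with $S/\tilde cS$. We obtain a triangle
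$$Z^*[p]\otimes^LS/\tilde cS\longrightarrow R/cR\longrightarrow(K/cK)^*[p+1].$$
By Proposition 2.2, the second map has loss at most $e(R/cR)+n-1$.

The first term is an iterated extension of the complexes $E_l^*[l]$ and $E_l^*[l+1]$ for $l>p$. At a prime of $S$ of height $l>p$, the module $R$ is zero or has positive depth, so $E_l$ vanishes there. Thus $E_l$ has codimension at least $l+1$. By Proposition 2.3 and Lemma 2.1, the first term has loss at most $2\epsilon(X)$. Consequently
$$\kappa(R/cR)\le e(R/cR)+n-1+2\epsilon(X).$$
Choose $\chi$ attaining $\Delta(X)$, and combine this with (7) and (8). ∎

## 5. Bounds in terms of the degree

### Proof of Theorem C(1)

Take $v=0$. Choose a general linear projection $x:V\to\mathbb C^d$ and a general linear function $y$. The global characteristic polynomial $\tilde\chi$ of $y$ has total degree $D$. Its discriminant is a nonzero polynomial of degree at most $D(D-1)$.

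The local polynomial $\chi$ is a monic factor of $\tilde\chi$, so $\operatorname{disc}\chi$ divides $\operatorname{disc}\tilde\chi$. Hence $\Delta(V,0)\le D(D-1)$.

By Abhyankar's inequality, a Cohen–Macaulay germ of multiplicity $e\le D$ has embedding dimension at most $d+D-1$. Applying Theorem B in a minimal embedding gives
$$b\le D(D-1)+(d+D-1)+d-2=D^2+2d-3.\qquad∎$$

### Proof of Theorem C(2)

We first bound the uniform Artin–Rees number in terms of the degrees of generators.

**Proposition 5.1.** *Let $J\subset\mathbb C[z_1,\dots,z_n]$ be a nonzero ideal generated in degrees at most $\delta$, where $\delta\ge1$, and let $S=\mathcal O_{\mathbb C^n,0}$. Then $\kappa(S/JS)\le(2\delta)^{2^{O(n)}}$.*

*Proof.* Suppose that a module $N$ is killed by a regular sequence $g_1,\dots,g_l$, and put $B=S/(g)$. An exact sequence $0\to N'\to B^r\to N\to0$ gives triangles
$$N'^*[j-1]\to N^*[j]\to(B^*[j])^r.$$
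For $j\le l$, Proposition 2.3 bounds the loss of the last term by $e(B)+n-1$.

For any module $N''$ we have $\kappa(N''^*)\le n-1$, since $R\operatorname{Hom}(N'',S/I^m)$ has no cohomology in negative degrees. Induction on $j$ therefore gives
$$\kappa(N^*[l])\le l\,(e(B)+n-1)+n-1.\tag{9}$$

The ideal generated by the homogenized generators of $J$ has regularity at most $(2\delta)^{2^{n-1}}$ [BM, Theorem 3.7]. Computing its Betti numbers by Koszul homology and then dehomogenizing, we obtain a free resolution $(\varphi_l)$ of $\mathbb C[z]/J$. Its ranks and the degrees of its entries are bounded by some $\Lambda=(2\delta)^{2^{O(n)}}$.

The minors of $\varphi_l$ of size $\operatorname{rank}\varphi_l$ have degree at most $\Lambda^2$. By Cramer's rule they kill the torsion of $\operatorname{coker}\varphi_l^*$, and hence they kill $E_l=\operatorname{Ext}^l_S(S/JS,S)$. By the Buchsbaum–Eisenbud criterion they generate an ideal of height at least $l$.

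So if $E_l\ne0$, then $l$ general linear combinations of these minors form a regular sequence in $S$ that kills $E_l$. Bézout's inequality gives $e(B)\le\Lambda^{2l}$ for this sequence.

Finally, $S/JS$ is an iterated extension of the complexes $E_l^*[l]$ for $1\le l\le n$. Apply (9) and Lemma 2.1. ∎

Hoa's regularity bound for reduced projective schemes [Ho] implies that the ideal $I(V)$ is generated in degrees at most $(2D)^{2^{O(n)}}$. The polynomial $c=\tilde\chi'(y)$ has degree at most $D-1$. In $\mathcal O_{V,0}$ it is a nonzerodivisor and a multiple of $\chi'(y)$. Apply Proposition 5.1 to $J=I(V)+(c)$ and use (7). ∎

### Proof of Corollary D

We use the geometric estimate of Ein and Lazarsfeld, as in [AW2]. Let $f_j$ be the homogenization of $F_j$ to degree $\delta$. Let $\Phi^h$ be the homogenization of $\Phi$, and put
$$\psi=z_0^{\mu\delta^dD}\,\Phi^h.$$

Let $X'$ be a component of the projective closure of $V$. If all $f_j$ vanish on $X'$, then so does $\psi$.

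Otherwise take the normalized blow-up of $(f)$ on $X'$, with exceptional divisor $E=\sum r_iE_i$. Let $H$ be the pullback of the hyperplane class. Both $H$ and $G=\delta H-E$ are globally generated, and $H+G$ is ample. Therefore
$$\delta^dD\ge(\delta H)^d-G^d=\sum_ir_i\,E_i\cdot\sum_{t=0}^{d-1}(\delta H)^tG^{d-1-t}\ge\sum_ir_i.$$
So $\psi$ vanishes to order at least $\mu r_i$ along each $E_i$ lying over $\{z_0=0\}$. Along the other $E_i$ the same holds by hypothesis.

It follows that $|\psi|\le C|f|^\mu$ on the unit sphere of $\widehat V$. Since $\deg\psi\ge\mu\delta$, the estimate also holds in the unit ball of $\widehat V$. Thus $\psi\in\overline{(f)^\mu}\subset(f)$ in $\mathcal O_{\widehat V,0}$. Take homogeneous components and set $z_0=1$.

The last assertion is Theorem C(1) for $\widehat V$, which has dimension $d+1$ and degree $D$. ∎

## 6. Sharpness

**The Artin–Rees bound.** Let $n\ge2$, $F=S=\Bbbk[[z_1,\dots,z_n]]$ and $F'=(z_1^e)$. Take
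$$I=(z_1,z_2^n,\dots,z_n^n),\qquad g=(z_2\cdots z_n)^{n-1}.$$
Since $(n-1)^2/n\ge n-2$, we have $z_1^eg\in\overline{I^{e+n-2}}\cap F'$. But $z_1^eg\notin IF'$. So the inclusion in Theorem A requires $k\ge e+n-2$, while the theorem gives $k=e+n-1$.

**Quadratic growth.** Let $q\ge2$ and $\phi=y-x^q$. The reduced plane curve $\phi\,(\phi+y^q)=0$ has degree $D=2q$. It has two smooth branches at the origin, each with parameter $x$.

The function $\phi$ vanishes on the first branch and has order $q^2$ on the second. Hence $\phi\in\overline{(x)^{q^2}}$. Its image in $R/(x)=\mathbb C\{y\}/(y^2)$ is $y\ne0$. Therefore $b\ge q^2=D^2/4$.

**Doubly exponential growth.** For each $j$, Mayr and Meyer [MM] construct $O(j)$ polynomials of bounded degree in $O(j)$ variables, together with an element of bounded degree in the ideal they generate. Every representation of this element has a term of degree at least $2^{2^j}$.

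Homogenizing gives forms $f_1,\dots,f_r,g$ in $d=O(j)$ variables $z=(z_0,\dots,z_{d-1})$. The least $t$ with $z_0^tg\in(f)$ satisfies $t\ge2^{2^j}-O(1)$. Consider the union of two smooth $d$-folds
$$V=\{y=0\}\cup\{y=f(z)\}\subset\mathbb C^d_z\times\mathbb C^r_y.$$
Its ambient dimension is $n=O(j)$, and its degree is $D\le2^{O(j)}$.

Write $z_0^tg=\sum q_if_i$ and put $\phi=\sum q_iy_i$. On $V$ we have $\phi\,(\phi-z_0^tg)=0$, so $\phi\in\overline{(z_0)^t}$.

Suppose that $\phi=z_0\psi$ in $\mathcal O_{V,0}$. Restricting to $\{y=0\}$ shows that $\psi\in(y)$. Restricting to the graph and taking homogeneous components then gives $z_0^{t-1}g\in(f)$, a contradiction.

Hence $b(V,0)\ge t\ge2^{2^j}-O(1)$. In particular, no bound of the form $(2D)^{\operatorname{poly}(n)}$ holds for all reduced equidimensional varieties.
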